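\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\sN}{\mathscr N}
\newcommand{\sH}{\mathscr H}
\newcommand{\sF}{\mathscr F}
\newcommand{\sL}{\mathscr L}
\newcommand{\sD}{\mathscr D}
\newcommand{\sP}{\mathscr P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\del}{\mathsf d}
\newcommand{\eps}{\varepsilon}

\title{Branching Brownian motion in an arbitrary environment,\\ seen from its tip}
\author{Claude}
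\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Near its tip, homogeneous branching Brownian motion converges to a randomly shifted decorated Poisson point measure. We show that this structure requires no homogeneity. Let particles on the line split at a rate $\xi(x)$, where $\xi$ is any measurable function bounded away from $0$ and $\infty$. We prove that the centred first passage times converge to a randomly shifted Gumbel law, that every limit of the extremal process is a decorated Poisson point measure, and that the configuration seen from the first particle to reach a given point converges as the starting point recedes. When $\xi$ is stationary and ergodic, the Gumbel parameter is the G\"artner--Freidlin exponent and the decorations are a stationary function of the environment. No mixing or velocity condition is needed. The proofs do not use the position of the front. They rest on the fact that the steepest entire solution of the F-KPP equation generates an extreme ray in a cone of additive functionals of the tree.
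\end{abstract}

\section{Introduction}

The extremes of branching Brownian motion and the fronts of the F-KPP equation \cite{KPP} have been studied together ever since McKean \cite{McK} related them. In a homogeneous medium, Bramson \cite{Bra} located the front and Lalley and Sellke \cite{LS87} explained the law of the rightmost particle. The cloud of particles around it was then described by Brunet and Derrida \cite{BD}, by A\"id\'ekon, Berestycki, Brunet and Shi \cite{ABBS} and by Arguin, Bovier and Kistler \cite{ABK}. The structure they found is believed to be universal. Spatial disorder is a severe test of this belief, since the known proofs rely on translation invariance and on knowing the position of the front up to a bounded error.

Fix $0<a\le b<\infty$. An \emph{environment} is a measurable function $\xi:\R\to[a,b]$, and we write $\xi^y:=\xi(y+\cdot)$. Under $\bP_x=\bP_x^\xi$, one particle starts from $x$. Particles move as independent Brownian motions with generator $\partial_x^2$, and a particle at $z$ splits in two at rate $\xi(z)$. Let $X_i(t)$ be the positions at time $t$, let $(\sF_t)$ be the natural filtration, and put
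$$
\sN(t):=\sum_i\delta_{X_i(t)},\qquad M(t):=\max_i X_i(t).
$$
The associated F-KPP equation is
\begin{equation}\label{kpp}
\partial_tu=\partial_x^2u+\xi(x)\,u(1-u).
\end{equation}

For $\xi\equiv1$, the theorem of Lalley and Sellke states that
$$
\lim_{s\to\infty}\lim_{t\to\infty}\bP_0\big(M(t)\le 2t-\tfrac32\log t+x\,\big|\,\sF_s\big)=\exp(-CZ\ee^{-x}),
$$
where $Z$ is the limit of the derivative martingale. By \cite{ABBS,ABK}, the measure $\sN(t)$ with the same centring converges to a Poisson point measure of intensity $CZ\ee^{-x}\dd x$ whose atoms carry independent decorations.

Much less is known when $\xi$ is random. The speed was found by G\"artner and Freidlin \cite{GF}. Tightness of $M(t)$ around its median was proved only recently, by \v Cern\'y, Drewitz and Oswald \cite{CDO}, under a mixing assumption and a condition on the speed. To our knowledge, neither a Lalley--Sellke representation nor any description of the extremal process was available.

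We obtain both, for every environment. The model is still invariant under translations of time, and time is the variable in which the Gumbel law and the exponential intensity appear. For a level $y$ to the right of the starting point, call \emph{arrivals at $y$} the times at which a particle hits $y$ and none of its ancestors did so before. Let $\sH_y$ be the point measure of these times and $\tau_y$ its first atom. Let $m(x,y)$ be the median of $\tau_y$ under $\bP_x$, and $m_y:=m(0,y)$. Every time $t>0$ equals $m_y$ for some $y$, namely a median of $\max_{s\le t}M(s)$.

\section{Main results}\label{S:main}

Let $\cM$ be the space of point measures on $\R$ which are finite on right half-lines, with convergence tested against bounded continuous functions vanishing near $-\infty$. Particle configurations are elements of $\cM$, and measures of arrival times are elements of its mirror image $\cM'$. We write $\langle g,\nu\rangle:=\int g\dd\nu$, and $\nu+s$ for the translate of $\nu$ by $s$. Random elements converge \emph{stably} if they converge in law jointly with every $\sF_\infty$-measurable random variable.

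Our first result is the Lalley--Sellke theorem for an arbitrary medium. It also identifies the random shift through the partition functions
$$
W_y(\eta):=\sum_{T\in\sH_y}\ee^{-\eta T}.
$$

\begin{theorem}\label{T:LS}
For every environment there are a constant $\theta\in(0,\infty)$ and a random variable $Z$, almost surely in $(0,\infty)$, such that the following holds under $\bP_0$.
\begin{itemize}
\item[(i)] For each $t\in\R$, almost surely,
$$
\lim_{s\to\infty}\lim_{y\to\infty}\bP_0(\tau_y-m_y>t\,|\,\sF_s)=\exp(-Z\ee^{\theta t}).
$$
\item[(ii)] For $\eta\ge\theta$, $W_y(\eta)$ is almost surely finite. There are constants $c_y(\eta)$ such that, as $y\to\infty$,
$$
c_y(\theta)W_y(\theta)\to Z\ \text{ in probability},\qquad
c_y(\eta)W_y(\eta)\to Z^{\eta/\theta}\,\mathbf S\ \text{ stably if }\eta>\theta .
$$
Here $\mathbf S$ is independent of $\sF_\infty$ and has Laplace transform $\exp(-q^{\theta/\eta})$.
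\end{itemize}
\end{theorem}

Part (ii) is the freezing transition of Derrida and Spohn \cite{DS}.

We turn to the extremal process. For a measure $\Lambda$ on $\cM\setminus\{0\}$ or $\cM'\setminus\{0\}$, let $\sL(\Lambda)$ be the sum of the atoms of a Poisson point measure of intensity $\Lambda$. Its Laplace functional is $\ee^{-\Lambda[g]}$, where
$$
\Lambda[g]:=\int(1-\ee^{-\langle g,\nu\rangle})\,\Lambda(\mathrm d\nu).
$$
This is a decorated Poisson point measure: the leading points of the clusters are Poissonian, and they are decorated independently.

\begin{theorem}\label{T:ext}
Fix an environment. Every sequence of levels $y\to\infty$ has a subsequence along which, stably under $\bP_0$,
$$
\sN(m_y)-y\to\sL(Z\Lambda),\qquad \sH_y-m_y\to\sL(Z\Lambda').
$$
The right-hand sides describe the conditional laws given $\sF_\infty$. The measures $\Lambda$ and $\Lambda'$ are deterministic and nonzero, and
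\begin{equation}\label{deco}
\Lambda'=\int_\R\theta\ee^{\theta s}\,P(\sD+s\in\cdot\,)\dd s
\end{equation}
for a point measure $\sD$ whose first atom is at $0$.
\end{theorem}

Thus the arrivals are obtained by taking a Poisson point measure $\sP$ of intensity $Z\theta\ee^{\theta s}\dd s$ and attaching an independent copy of $\sD$ to each atom. Only $\Lambda$ and $\sD$ depend on the subsequence, as one expects since they feel the environment around $y$. If we fix the place of observation and move the starting point instead, no extraction is needed.

\begin{theorem}\label{T:tip}
For every environment, the law of $\sN(\tau_0)$ under $\bP_x$ converges in $\cM$ as $x\to-\infty$.
\end{theorem}

Now let $\xi$ be random, with a law $\mathbb P$ which is stationary and ergodic under the shifts $\xi\mapsto\xi^y$, $y\in\R$. Environments carry the weak-$*$ topology. The \emph{annealed} law is $\mathbb P(\mathrm d\xi)\bP_0^\xi$. Let $\lambda_0$ be the top of the spectrum of $\partial_x^2+\xi$ in $L^2(\R)$, which is almost surely constant. The Lyapunov exponent is
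$$
\gamma(\eta):=-\mathbb E\log\bE_0[W_1(\eta)],\qquad\eta>\lambda_0 .
$$
We shall see that there is $\eta^*\in[\lambda_0,\infty)$ such that $\gamma(\eta)/\eta$ increases strictly on $(\lambda_0,\eta^*)$ and decreases strictly on $(\eta^*,\infty)$. This is the optimal exponent in the G\"artner--Freidlin formula $\inf_\eta\eta/\gamma(\eta)$ for the speed.

\begin{theorem}\label{T:erg}
Let the environment be stationary and ergodic.
\begin{itemize}
\item[(i)] $\mathbb P$-almost surely, $\theta=\eta^*$.
\item[(ii)] There is a measurable family $(\Lambda_\xi)$ such that, for all $g\in C_c^+(\R)$ and $A\in\sF_\infty$,
$$
\bE_0\big[\one_A\,\ee^{-\langle g,\sN(m_y)-y\rangle}\big]-\bE_0\big[\one_A\,\ee^{-Z\Lambda_{\xi^y}[g]}\big]\longrightarrow0
$$
in $\mathbb P$-probability as $y\to\infty$. The same holds for $\sH_y-m_y$, with a family $(\Lambda'_\xi)$ of the form \eqref{deco}.
\item[(iii)] Let $V(t):=(\xi^{M(t)},\sN(t)-M(t))$ be the medium and the particles seen from the tip. The annealed law of $V(\tau_y)$ converges as $y\to\infty$. The average over $t\in[0,T]$ of the annealed law of $V(t)$ converges as $T\to\infty$.
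\end{itemize}
\end{theorem}

The limits in Theorems \ref{T:tip} and \ref{T:erg} are expressed through the F-KPP equation. For $z\in\R$ and a measurable $\beta:\R\to[0,1]$, put
\begin{equation}\label{front}
u^z_\beta(t,x):=1-\bE_x\prod_{T\in\sH_z}\big(1-\beta(t-T)\big),\qquad t\in\R,\ x\le z .
\end{equation}
This function solves \eqref{kpp} for $x<z$, with boundary value $\beta$ at $z$. We call it a \emph{front} if $\beta$ vanishes on a left half-line but not almost everywhere. One example is $G^z(t,x):=\bP_x(\tau_z\le t)$. Another is any solution of the Cauchy problem whose initial datum is nontrivial and vanishes on $(-\infty,z]$, extended by $0$ to negative times. The next theorem says that any two fronts eventually differ by a constant delay.

\begin{theorem}\label{T:delay}
For every environment and every front $u$, there is a unique $\del(u)=\del_\xi(u)\in\R$ such that
$$
\lim_{x\to-\infty}\ \sup_{t\in\R}\big|u(t,x)-G^0(t-\del(u),x)\big|=0 .
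$$
\end{theorem}

The measure in Theorem \ref{T:erg} is then given by $\Lambda_\xi[g]=\ee^{-\theta\del_\xi(u)}$, where $u$ is the solution with initial datum $1-\ee^{-g}$. We also need one quantitative estimate.

\begin{proposition}\label{P:tight}
For all $R,K\ge0$ and $\eps>0$ there is $N$, independent of $\xi$, with the following property. If $y-x\ge N$, then with $\bP_x$-probability at least $1-\eps$ there are at most $N$ arrivals at $y-R$ before time $m(x,y)+K$, and none before time $m(x,y)-N$.
\end{proposition}

Section \ref{S:disc} discusses earlier work and Section \ref{S:prel} collects comparison lemmas. Theorem \ref{T:delay}, Proposition \ref{P:tight} and Theorem \ref{T:tip} are proved in Sections \ref{S:delay}, \ref{S:tight} and \ref{S:tip}. Section \ref{S:crit} contains the central argument and the proof of Theorem \ref{T:LS}. Theorems \ref{T:ext} and \ref{T:erg} are deduced in the last two sections.

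\section{Related results and discussion}\label{S:disc}

Lalley and Sellke treated localized inhomogeneities in \cite{LS88}. In \cite{LS92} they considered general one-dimensional branching diffusions, and showed that the distribution function of $M(t)$ under $\bP_x$ converges when it is evaluated at a quantile taken under $\bP_0$. On the analytic side, Ducrot, Giletti and Matano \cite{DGM} and Nadin \cite{Nad} developed the steepness argument of \cite{KPP} in heterogeneous media. In particular Nadin constructed, in a general medium, an entire solution which is steeper than all others, and proved that it is unique up to translations in time. The mere convergence in law of $\tau_y-m_y$ (Lemma \ref{L:crit}) belongs to this circle of ideas, and we do not claim it as new. What is new in Theorem \ref{T:LS} is the form of the limit, and the fact that a single variable $Z$ governs all observables near the tip.

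For periodic $\xi$, the logarithmic delay was found by Hamel, Nolen, Roquejoffre and Ryzhik \cite{HNRR}, and the limit law of the maximum by Lubetzky, Thornett and Zeitouni \cite{LTZ}. The martingales are studied in \cite{RSY}. For mixing random environments, \v Cern\'y and Drewitz \cite{CD} and Drewitz and Schmitz \cite{DSc} proved invariance principles for the front and located it up to a logarithmic error. Tightness was obtained along subsequences by Kriechbaum \cite{Kri}, for branching random walks, and then in \cite{CDO}. The transition zone of \eqref{kpp} can have unbounded width in space \cite{CDS}, which is one reason to work with translations in time.

Our results contain the periodic and homogeneous cases. If $\xi$ has period $\ell$, then $\xi^y$ is constant along $y\in y_0+\ell\mathbb Z$, and the proof of Theorem \ref{T:erg}(ii) gives convergence in Theorem \ref{T:ext} along the whole progression. If $\xi$ is constant, translating $g$ by $y$ adds $\del(G^y)$ to the delay, and $\del(G^y)$ is linear in $y$. Hence $\Lambda$ too has an exponential intensity and identically distributed decorations. This is Theorem 2.1 of \cite{ABBS} with an implicit centring, obtained without Bramson's estimates.

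Several of our tools are borrowed. Reading the statistics of the tip from delays of fronts is the idea of Brunet and Derrida \cite{BD}. The passage from translation covariance to \eqref{deco} follows Maillard \cite{Mai}. Intersection arguments were used for homogeneous fronts by Uchiyama \cite{Uch} and Lau \cite{Lau}. The proof of Proposition \ref{P:tight} follows the strategy of \cite{CDO}, which is to compare two solutions far ahead of the front and to carry the comparison back by Sturm's principle. The correspondence between solutions and additive functionals is familiar from the smoothing transform \cite{ABM}, and deducing exponential behaviour from extremality is the classical argument of Choquet and Deny. The main new steps are the contraction in Lemma \ref{L:dich} and the extremality in Proposition \ref{P:extreme}.

Three questions are not settled here. We give no expansion of $m_y$. We describe the decorations by their Laplace functionals, and not by a backward spine as in \cite{ABBS}. Finally, the time average in Theorem \ref{T:erg}(iii) is natural at this level of generality, because periodic fronts pulsate, but we have not removed it for mixing environments.

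\section{Comparison of solutions}\label{S:prel}

Under $P_x$, let $B$ be a Brownian motion with generator $\partial_x^2$ started from $x$, and let $T_y$ be its hitting time of $y$. Until the end of Section \ref{S:tight}, constants may depend on $a$ and $b$ but not on $\xi$.

A \emph{solution} is a continuous $[0,1]$-valued function which satisfies \eqref{kpp} in the sense of distributions. We recall some standard facts. Since $|\partial_tu-\partial_x^2u|\le b$, solutions have a common modulus of continuity at distance $1$ from the boundary of their domain. Families of solutions are therefore relatively compact, and their limits are solutions. McKean's formula
\begin{equation}\label{mck}
1-u(t,x)=\bE_x\prod_i\big(1-u(t-s,X_i(s))\big),\qquad s\ge0,
\end{equation}
characterizes solutions on the whole line. If $u$ and $\tilde u$ are solutions in a rectangle, a quadrant or a half-plane which is bounded below in time, and $\sigma$ is the exit time of $(t-s,B_s)$ from this set, then
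\begin{equation}\label{fk}
(u-\tilde u)(t,x)=E_x\Big[\ee^{\int_0^\sigma\xi(B_s)(1-u-\tilde u)(t-s,B_s)\dd s}\,(u-\tilde u)(t-\sigma,B_\sigma)\Big].
\end{equation}
The many-to-one formula gives
\begin{equation}\label{speed}
G^y(t,x)\le\bE_x\,\sH_y([0,t])=E_x\Big[\ee^{\int_0^{T_y}\xi(B_s)\dd s};\,T_y\le t\Big]\le\ee^{bt-(y-x)^2/4t}.
\end{equation}

The quadrant $Q=[t_0,\infty)\times(-\infty,x_0]$ has a \emph{base} $\{t=t_0\}$ and a \emph{side} $\{x=x_0\}$. For $\kappa\in[0,1]$ the function $\kappa\tilde u$ is a subsolution, so that
\begin{equation}\label{kappa}
u\ge\kappa\tilde u\ \text{ on the base and the side}\quad\Longrightarrow\quad u\ge\kappa\tilde u\ \text{ on }Q .
\end{equation}

\begin{lemma}\label{L:hair}
For $\eps\in(0,1)$ there is $R=R(\eps)\ge2$, and for $\delta>0$ there are $K,c>0$, with the following property. If $u$ is a solution on $\R\times(-\infty,x+R)$ and $u(t,x)\ge\delta$, then $u(t',x)\ge c$ for $t'\ge t$, and $u(t',x)\ge1-\eps$ for $t'\ge t+K$.
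\end{lemma}

\begin{proof}
We have $u(t,\cdot)\ge\delta/2$ on $[x-r,x+r]$ for some $r=r(\delta)$. Hence $u$ dominates the solution of $\partial_tw=\partial_x^2w+aw(1-w)$ in $(x-R,x+R)$ with zero boundary values and initial datum $\frac\delta2\one_{[x-r,x+r]}$. This solution is positive. For large $R$ it converges to the unique positive steady state, whose value at the centre tends to $1$ as $R\to\infty$.
\end{proof}

For $\delta\in(0,1)$, let $\cU_\delta(y)$ be the set of fronts $u^z_\beta$ such that
$$
|z-y|\le1/\delta,\qquad\beta=0\text{ on }(-\infty,-1/\delta),\qquad\int_{-\infty}^{1/\delta}\beta\ge\delta .
$$
It contains $G^y$, and every front belongs to $\cU_\delta(0)$ for some $\delta$.

\begin{lemma}\label{L:trap}
For $\delta,\eps\in(0,\frac12)$ there is $K$ such that, for $u\in\cU_\delta(y)$ and $x\le y-K$,
$$
u(t,x)\le\eps\ \text{ if }t\le m(x,y)-K,\qquad u(t,x)\ge1-\eps\ \text{ if }t\ge m(x,y)+K .
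$$
In particular $\tau_y-m(x,y)$ is tight under $\bP_x$ as $y-x\to\infty$.
\end{lemma}

\begin{proof}
For $u=G^y$ this follows from Lemma \ref{L:hair}, because $G^y(m(x,y),x)=\frac12$. Now let $u=u_\beta^z$ and $\tilde u$ belong to $\cU_\delta(y)$, and put $x_0:=y-1/\delta-R(\eps)$. Following one line of descent,
$$
u(1+1/\delta,x_0)\ge E_{x_0}\,\beta(1+1/\delta-T_z)\ge c(\delta,\eps)>0 .
$$
By Lemma \ref{L:hair}, $u(\cdot,x_0)\ge1-\eps$ after a bounded time. Since $\tilde u$ vanishes up to time $-1/\delta$, \eqref{kappa} gives $u(t+K',x)\ge(1-\eps)\tilde u(t,x)$ for all $t$ and all $x\le x_0$, with $K'=K'(\delta,\eps)$. Apply this to the pairs $(u,G^y)$ and $(G^y,u)$, with a smaller $\eps$.
\end{proof}

A function on an ordered set is \emph{upcrossing} if it never takes a positive value before a negative one. We say that $u$ is \emph{steeper} than $\tilde u$, and write $u\succeq\tilde u$, if $x\mapsto(u-\tilde u)(t,x)$ is upcrossing for each $t$. This relation is preserved by pointwise limits. The next lemma is Sturm's principle, with the proof of Karlin and McGregor \cite{KM}.

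\begin{lemma}\label{L:sturm}
Order the boundary of a quadrant by going along the base from left to right, and then up the side. If the difference $w$ of two solutions is upcrossing on the boundary, then $w(t,\cdot)$ is upcrossing for every $t$.
\end{lemma}

\begin{proof}
Split \eqref{fk} as $w(t,x)=I_+(x)-I_-(x)$ according to the sign of $w$ at the exit point. For $x_1<x_2$, write $I_+(x_1)I_-(x_2)$ as an expectation over two independent paths. A pair of paths contributes only if their exit points are in reverse order, and then they meet before either exits. Exchanging them after the first meeting preserves their joint law and the product of their exponential weights. Hence $I_+(x_1)I_-(x_2)\le I_-(x_1)I_+(x_2)$, which rules out $w(t,x_1)>0>w(t,x_2)$.
\end{proof}

Since $G^z$ equals $0$ on the base of $[0,\infty)\times(-\infty,z]$ and $1$ on its side,
\begin{equation}\label{steepG}
G^z(\cdot-s,\cdot)\succeq u\quad\text{on }x<z
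\end{equation}
for all $s\in\R$, whenever $u=u^z_\beta$ or $u$ is a solution on $\R^2$.

\section{The delay of a front: proof of Theorem \ref{T:delay}}\label{S:delay}

\begin{lemma}\label{L:dich}
Let $u=u^z_\beta$ be a front, $s\in\R$ and $G:=G^z(\cdot-s,\cdot)$. At least one of the following holds:
$$
\text{\rm(a)}\ \ \limsup_{x\to-\infty}\sup_t\,(u-G)(t,x)\le0,\qquad\quad
\text{\rm(b)}\ \ \liminf_{x\to-\infty}\inf_t\,(u-G)(t,x)\ge0 .
$$
\end{lemma}

\begin{proof}
Suppose that (a) fails. There are $\eps>0$ and points $(t_k,x_k)$ with $x_k\to-\infty$ at which $u\ge G+\eps$. By \eqref{speed}, $t_k\to\infty$. We may assume that $t_{k+1}\ge t_k+1$, $x_{k+1}\le x_k-1$ and $x_1\le z-R(\frac12)$. Let
$$
Q_k:=[t_k,\infty)\times(-\infty,x_k].
$$
By \eqref{steepG}, $u\ge G$ on the base of $Q_k$. By Lemma \ref{L:hair}, $u\ge c$ on its side, with $c>0$ independent of $k$. Let $\rho_k$ be the least $\rho\in[0,1]$ such that $G-u\le\rho G$ on $Q_k$. We claim that
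\begin{equation}\label{contr}
\rho_{k+1}\le(1-c')\rho_k
\end{equation}
for some $c'>0$ independent of $k$.

Let $(t,x)$ be a point on the side of $Q_{k+1}$ at which $G>u$. Both functions are at least $c/2$ on the box $[t-r,t]\times[x-r,x+r]$, for some $r=r(c)\le1$. This box is contained in $Q_k$. Let $\sigma$ be the exit time from it, and put
$$
\Phi:=\ee^{\int_0^\sigma\xi(B_q)(1-G)(t-q,B_q)\dd q}\;G(t-\sigma,B_\sigma)\ \ge\ c/2 .
$$
Formula \eqref{fk} for the pair $(G,0)$ reads $G(t,x)=E_x\Phi$. For the pair $(G,u)$ it gives
$$
(G-u)(t,x)\le\rho_k\,E_x\big[\Phi\,\ee^{-ac\sigma/2}\big]\le\rho_k\big(G(t,x)-c'\big),\qquad
c':=\frac c2\,E_x\big[1-\ee^{-ac\sigma/2}\big].
$$
As $G\le1$, we get $G-u\le(1-c')\rho_kG$ on the side of $Q_{k+1}$. This inequality also holds on the base, so \eqref{contr} follows from \eqref{kappa}.

Thus $\rho_k\to0$. We have $u-G\ge-\rho_k$ on $Q_k$, while $\sup_{t\le t_k}G(t,x)\to0$ as $x\to-\infty$. This proves (b).
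\end{proof}

\begin{proof}[Proof of Theorem \ref{T:delay}]
Since $G^z$ is nondecreasing in time, if (b) holds for some $s$ then it holds for all larger $s$. By Lemma \ref{L:trap}, (a) fails for large $s$ and (b) fails for large $-s$. So the infimum $s_0$ of the values for which (b) holds is finite. Then (b) holds for $s>s_0$ and (a) holds for $s<s_0$. By the uniform continuity of $G^z$,
$$
\sup_t|u(t,x)-G^z(t-s_0,x)|\to0\qquad\text{as }x\to-\infty .
$$
To the left of any $z'<z$, the front $u$ is of the form $u^{z'}_{\beta'}$, with $\beta'=u(\cdot,z')$. We may therefore take the same level $z$ for $u$ and for $G^0$, and subtracting the two values of $s_0$ gives $\del(u)$.

For any $s$ and $s'$ we have $\int_\R\big(G^0(t-s,x)-G^0(t-s',x)\big)\dd t=s'-s$. By the tightness of $\tau_0-m(x,0)$, all but a small part of this integral comes from a bounded window around $m(x,0)$. Hence, for two fronts $u$ and $\tilde u$,
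\begin{equation}\label{integral}
\lim_{K\to\infty}\limsup_{x\to-\infty}\bigg|\int_{m(x,0)-K}^{m(x,0)+K}(u-\tilde u)(t,x)\dd t-\big(\del(\tilde u)-\del(u)\big)\bigg|=0 .
\end{equation}
In particular the delay is unique.
\end{proof}

\section{The number of arrivals: proof of Proposition \ref{P:tight}}\label{S:tight}

By Lemma \ref{L:trap}, $|m(x,y)-m(x,y-R)|$ is bounded in terms of $R$. We may thus assume that $R=0$, and also that $y=0$. Write $G=G^0$ and $v:=2\sqrt{b+1}$. By \eqref{speed},
\begin{equation}\label{cone}
G(r,x)\le\ee^{-r}\qquad\text{if }x\le-vr .
\end{equation}
For $\alpha\in(0,1)$, let $u_\alpha(t,x):=1-\bE_x\big[(1-\alpha)^{\sH_0([0,t])}\big]$. This is the front with boundary value $\alpha\one_{[0,\infty)}$.

\begin{lemma}\label{L:fast}
There is $t_0$, and for each $S\ge0$ there is $\alpha>0$, such that $u_\alpha(t+S,x)\le G(t,x)$ whenever $t\ge t_0$ and $-4vt\le x<0$.
\end{lemma}

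\begin{proof}
By \eqref{steepG}, it is enough to find $L\ge4vt$ with $u_\alpha(t+S,-L)<G(t,-L)$.

Fix $\eta>b$ such that $\eta-b\ge4v(\sqrt\eta+1)$. For an integer $L$, let $\hat P_L$ be the probability with density $\varphi_L^{-1}\exp\int_0^{T_0}(\xi(B_s)-\eta)\dd s$ with respect to $P_{-L}$, where $\varphi_L$ is the normalizing constant. Under $\hat P_L$ the crossing times $\sigma_k:=T_{-k+1}-T_{-k}$, $1\le k\le L$, are independent, and their laws do not depend on $L$. Since $E_0\ee^{-\eta T_1}=\ee^{-\sqrt\eta}$, the density of $\sigma_k$ with respect to the $P_0$-law of $T_1$ lies between $\ee^{-\eta s}$ and $\ee^{\sqrt\eta-(\eta-b)s}$. Consequently the means and variances of the $\sigma_k$ are bounded below, their third moments are bounded above, and $\hat E_L\ee^{(\eta-b)\sigma_k}\le\ee^{\sqrt\eta}$. The last bound gives
\begin{equation}\label{chern}
\hat E_L\sigma_k\le\frac1{4v},\qquad\hat P_L\Big(\sigma_1+\dots+\sigma_k\ge\frac k{4v}\Big)\le\ee^{-k}.
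\end{equation}

Given a large $t$, choose $L$ with $t\le\hat E_LT_0\le t+1$. Then $L\ge4vt$. By the Berry--Esseen theorem, each of $T_0$ and $\sum_{k>L/2}\sigma_k$ falls in any given unit interval with probability at most $CL^{-1/2}$. The same theorem provides an integer $J$ such that $\hat P_L(t-J\le T_0\le t)\ge L^{-1/2}$ for large $t$. The first bound yields
\begin{equation}\label{up}
u_\alpha(t+S,-L)\le\alpha\,\varphi_L\,\hat E_L\big[\ee^{\eta T_0};T_0\le t+S\big]\le C\alpha\,\ee^{\eta S}\,\varphi_L\ee^{\eta t}L^{-1/2}.
\end{equation}
On the other hand, by \eqref{fk},
$$
G(t,-L)=\varphi_L\,\hat E_L\Big[\ee^{\eta T_0-\int_0^{T_0}\xi(B_s)G(t-s,B_s)\dd s};\,T_0\le t\Big].
$$

Let $\mathcal A$ be the event that $t-J\le T_0\le t$ and that $\sigma_1+\dots+\sigma_k<k/(4v)$ for all $k_0\le k\le L/2$. Conditioning on $(\sigma_k)_{k\le L/2}$ and using \eqref{chern}, we get
$$
\hat P_L(\mathcal A)\ge(1-CJ\ee^{-k_0})L^{-1/2}\ge\tfrac12L^{-1/2}
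$$
for a suitable constant $k_0$. On $\mathcal A$, we claim that $B_{t-r}\le-vr$ for $r_0\le r\le t$, where $r_0:=\max(k_0,2J)$. If not, put $k:=\lceil vr\rceil$, which lies in $[k_0,L/2]$. The path has hit $-k$ by time $t-r$, so
$$
r-J\le T_0-(t-r)\le\sigma_1+\dots+\sigma_k<k/(4v)\le r/2 ,
$$
which is impossible. By \eqref{cone}, it follows that $\int_0^{T_0}G(t-s,B_s)\dd s\le r_0+1$ on $\mathcal A$. Therefore $G(t,-L)\ge c\,\varphi_L\ee^{\eta t}L^{-1/2}$, and this exceeds \eqref{up} when $\alpha$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:tight}]
Write $m=m(x,0)$. By Lemma \ref{L:trap}, choose $K'$ such that $G(m-K',x)\le\eps/3$ for large $|x|$. By \eqref{speed} and \eqref{cone}, $m\to\infty$ and $|x|\le vm$ as $x\to-\infty$. So Lemma \ref{L:fast} applies with $t=m-K'$ and $S=K+K'$, and gives $u_\alpha(m+K,x)\le\eps/3$. If $N\ge K'$ and $(1-\alpha)^N\le\frac12$, then $\bP_x(\sH_0([0,m+K])>N)\le2\eps/3$, which concludes the proof.
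\end{proof}

We shall use the proposition as follows. Outside an event of probability $\eps$, all particles which visit $[y-R,\infty)$ before time $m(x,y)+K$ belong to at most $N$ branching Brownian motions. These start from $y-R$, branch at rate at most $b$, and run for a time at most $N+K$. Hence the number of these particles, their distance from $y$, and the moduli of continuity of their paths after arrival are all tight as $y-x\to\infty$, uniformly in $\xi$.

\section{The process seen from its tip: proof of Theorem \ref{T:tip}}\label{S:tip}

By the last remark and Lemma \ref{L:trap}, the laws of $\sN(\tau_0)$ are tight in $\cM$. It remains to show that their Laplace functionals converge. Fix $g\in C_c^+(\R)$, with support in $[-R+1,\infty)$ for some $R\ge1$. For $h\ge0$, let
$$
w_h(t,x):=1-\bE_x\big[\ee^{-\langle g,\sN(t)\rangle};\,\tau_0>t-h\big]
$$
if $t\ge0$, and $w_h:=0$ if $t<0$. The variable under the expectation factorizes over the arrivals at $-R$, so $w_h$ is a front. Moreover
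$$
(w_0-w_h)(t,x)=\bE_x\big[\ee^{-\langle g,\sN(t)\rangle};\,\tau_0\le t<\tau_0+h\big].
$$
By the tightness of $\tau_0-m(x,0)$, the integral of this function over $|t-m(x,0)|>K$ is small when $K$ is large. Hence \eqref{integral} gives
\begin{equation}\label{aver}
\lim_{x\to-\infty}\int_0^h\bE_x\,\ee^{-\langle g,\sN(\tau_0+r)\rangle}\dd r=\del(w_h)-\del(w_0).
\end{equation}

Call a particle \emph{relevant} if its line of descent has hit $-R$. The number of relevant particles at time $\tau_0+1$ is tight, and so are the moduli of continuity of their paths after arrival. Let $h\le1$. Since $\tau_0$ is a stopping time, the probability that this number is at most $N$ and that a relevant particle splits during $[\tau_0,\tau_0+h]$ is at most $Nbh$. If no such splitting occurs, $\langle g,\sN\rangle$ changes only through the motion of relevant particles, and those which arrive at $-R$ must travel a distance $1$ before they contribute. Therefore
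$$
\lim_{h\to0}\limsup_{x\to-\infty}\ \sup_{0\le r\le h}\bE_x\big|\ee^{-\langle g,\sN(\tau_0+r)\rangle}-\ee^{-\langle g,\sN(\tau_0)\rangle}\big|=0 .
$$
Together with \eqref{aver}, this shows that the two limits below exist and are equal:
$$
\lim_{x\to-\infty}\bE_x\,\ee^{-\langle g,\sN(\tau_0)\rangle}=\lim_{h\to0}\frac{\del(w_h)-\del(w_0)}h .
$$
The theorem is proved.\qed

\section{The critical wave: proof of Theorem \ref{T:LS}}\label{S:crit}

The environment is now fixed. Let $\cE$ be the set of solutions on $\R^2$ other than the constants $0$ and $1$. By \eqref{mck}, every $u\in\cE$ satisfies $0<u<1$. By Lemma \ref{L:hair}, $u(t,x)\to1$ as $t\to\infty$ and $u(t,x)\to0$ as $t\to-\infty$. Following \cite{Nad}, we call $u\in\cE$ \emph{critical} if $u\succeq\tilde u$ for all $\tilde u\in\cE$.

\begin{lemma}\label{L:crit}
If $u,\tilde u\in\cE$ satisfy $u\succeq\tilde u$, $\tilde u\succeq u$ and $u(0,0)=\tilde u(0,0)$, then $u=\tilde u$. As $y\to\infty$, $G^y(m_y+\cdot,\cdot)$ converges locally uniformly to a critical solution $u^*$. Every critical solution is a time translate of $u^*$.
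\end{lemma}

\begin{proof}
For each $t<0$, the function $(u-\tilde u)(t,\cdot)$ does not change sign. By \eqref{fk} at the point $(0,0)$, it vanishes. Hence $u=\tilde u$. Every limit point of $G^y(m_y+\cdot,\cdot)$ equals $\frac12$ at $(0,0)$ and is critical by \eqref{steepG}. The remaining claims follow from the first one.
\end{proof}

Note that $u^*$ is nondecreasing in time. To find its form, we give $\cE$ a linear structure. For a functional $Y$ of the branching Brownian motion, let $Y^{i,s}$ be its value on the subtree of the particle $i$ alive at time $s$, with the clock reset to $0$. An \emph{additive family} is a family $(Y(t))_{t\in\R}$ of measurable $[0,\infty]$-valued functionals such that, for all $x,t\in\R$ and $s\ge0$,
\begin{equation}\label{add}
Y(t)=\sum_iY^{i,s}(t-s)\qquad\bP_x\text{-almost surely}.
\end{equation}
Equalities and inequalities between families are meant $\bP_x$-almost surely, for each $t$ and $x$.

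Given an additive family, put $u_Y(t,x):=1-\bE_x\ee^{-Y(t)}$. By \eqref{add},
\begin{equation}\label{mart}
\bE_x\big[\ee^{-Y(t)}\,\big|\,\sF_s\big]=\prod_i\big(1-u_Y(t-s,X_i(s))\big).
\end{equation}
So $u_Y$ satisfies \eqref{mck} and is a solution on $\R^2$. It determines $Y$, because the left-hand side of \eqref{mart} converges to $\ee^{-Y(t)}$ as $s\to\infty$. Conversely, for any solution $u$ on $\R^2$, the product in \eqref{mck} is a bounded martingale in $s$. Writing its limit as $\ee^{-Y(t)}$ defines an additive family with $u_Y=u$. Thus $Y\mapsto u_Y$ is a bijection, and it preserves the order in both directions.

\begin{lemma}\label{L:finite}
If $u_Y\in\cE$, then $0<Y<\infty$.
\end{lemma}

\begin{proof}
The families $\infty\cdot\one_{\{Y=\infty\}}\le Y\le\infty\cdot\one_{\{Y>0\}}$ are additive. It is therefore enough to show that a family $Y$ with values in $\{0,\infty\}$ cannot have $u:=u_Y\in\cE$.

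Suppose that it does. Then $u(t,x)=\bP_x(Y(t)=\infty)$. Choose $t<t'$ with $u(t,0)<u(t',0)$, so that $\mathcal A:=\{Y(t)=0,\,Y(t')=\infty\}$ has positive $\bP_0$-probability. Let $h:=t'-t+1$. Mark the particle $i$ alive at time $nh$ if $Y^{i,nh}(t'-nh)=\infty$. By \eqref{add}, on $\mathcal A$ there is a line of descent which is marked at all times $nh$.

Fix $D>0$. Let $N_n$ be the number of marked particles at time $(n+1)h$ whose displacement since time $nh$ is at most $D$ in absolute value. Let $p_s$ be the heat kernel. We have $p_h\le Cp_1$ on $[-D,D]$, and $u(r,\cdot)\ge p_1*u(r-1,\cdot)$. Since $t'-(n+1)h=t-nh-1$, the many-to-one formula gives
\begin{align*}
\bE_0[N_n\,|\,\sF_{nh}]&\le\ee^{bh}\sum_i\int_{-D}^Dp_h(z)\,u(t-nh-1,X_i(nh)+z)\dd z\\
&\le C\ee^{bh}\sum_iu(t-nh,X_i(nh)).
\end{align*}
By \eqref{mart}, the last sum tends to $0$ on $\{Y(t)=0\}$. Hence $\bP_0(\mathcal A,\,N_n\ge1)\to0$.

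It follows that, with probability tending to $\bP_0(\mathcal A)$, the event $\mathcal A$ occurs and $N_k=0$ for at least half of the indices $k<n$. In that case the absolute values of the first $n$ increments of a marked line add up to at least $Dn/2$. But the expected number of particles at time $nh$ with this property is at most $\big(\ee^{bh-D/2}E_0\ee^{|B_h|}\big)^n$. For large $D$ this tends to $0$, a contradiction.
\end{proof}

The next lemma is a law of large numbers for any part of the sum \eqref{add}.

\begin{lemma}\label{L:lln}
Let $Y$ be a finite additive family and $\ell_Y:=-\log(1-u_Y)$. Fix $t$ and $x$. For each $s$, let $I_s$ be an $\sF_s$-measurable set of particles alive at time $s$. Then, in $\bP_x$-probability as $s\to\infty$,
$$
\sum_{i\in I_s}Y^{i,s}(t-s)-\sum_{i\in I_s}\ell_Y(t-s,X_i(s))\longrightarrow0 .
$$
\end{lemma}

\begin{proof}
Given $\sF_s$, the variables $U_i:=\exp\big(\ell_Y(t-s,X_i(s))-Y^{i,s}(t-s)\big)$ are independent with mean $1$. Their second moments are at least $1$, so
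$$
\bE_x\Big[\prod_{i\in I_s}U_i^2\,\Big|\,\sF_s\Big]\le\bE_x\Big[\prod_iU_i^2\,\Big|\,\sF_s\Big]
=\frac{\bE_x[\ee^{-2Y(t)}\,|\,\sF_s]}{\bE_x[\ee^{-Y(t)}\,|\,\sF_s]^2}\longrightarrow1
$$
almost surely. The conditional variance of $\prod_{i\in I_s}U_i$ thus tends to $0$.
\end{proof}

We come to the main step.

\begin{proposition}\label{P:extreme}
Let $u_Y$ be critical, and let $\tilde Y\le Y$ be an additive family. Then $\tilde Y=p_0Y$ for a constant $p_0\in[0,1]$.
\end{proposition}

\begin{proof}
Fix $p\in(0,1)$. By Lemma \ref{L:finite},
$$
Y_1:=\tilde Y/p\qquad\text{and}\qquad Y_2:=(Y-\tilde Y)/(1-p)
$$
are finite additive families. They satisfy
\begin{equation}\label{balance}
p\,(Y_1-Y)=(1-p)(Y-Y_2).
\end{equation}
Since $u_Y$ is steeper than both $u_{Y_1}$ and $u_{Y_2}$, for each time $r$ there are thresholds $z_1(r),z_2(r)\in[-\infty,\infty]$ such that
$$
\ell_{Y_j}(r,x)\ge\ell_Y(r,x)\ \text{ for }x\le z_j(r),\qquad
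\ell_{Y_j}(r,x)\le\ell_Y(r,x)\ \text{ for }x>z_j(r).
$$

Suppose first that $z_2(r)\le z_1(r)$ along a sequence $r\to-\infty$. Fix $t$ and $x$, and let $s=t-r$ along this sequence. Let $I_s$ be the set of particles at time $s$ whose position is at most $z_1(r)$. Lemma \ref{L:lln}, applied to $Y_1$ and $Y$, gives
$$
\sum_{i\in I_s}(Y_1-Y)^{i,s}(r)\ge-o(1)
$$
in $\bP_x$-probability. All other particles lie to the right of $z_2(r)$. The same lemma, applied to $Y$ and $Y_2$, gives with \eqref{balance}
$$
\sum_{i\notin I_s}(Y_1-Y)^{i,s}(r)=\frac{1-p}p\sum_{i\notin I_s}(Y-Y_2)^{i,s}(r)\ge-o(1).
$$
By \eqref{add}, the two left-hand sides add up to $Y_1(t)-Y(t)$. Hence $\tilde Y\ge pY$.

Otherwise $z_1(r)\le z_2(r)$ along a sequence $r\to-\infty$. Exchanging the roles of the two indices gives $Y_2\ge Y$, that is, $\tilde Y\le pY$.

The thresholds are deterministic and do not depend on $t$ or $x$. So for each $p$, one of the two inequalities holds between the families. Let $p_0$ be the supremum of the $p\in[0,1)$ for which $\tilde Y\ge pY$. Then $\tilde Y=p_0Y$.
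\end{proof}

\begin{corollary}\label{C:liouville}
There are $\theta\in(0,\infty)$ and a functional $Z$, almost surely in $(0,\infty)$ under every $\bP_x$, such that the additive family of $u^*$ is $Z\ee^{\theta t}$. Moreover, let $y_n\to\infty$ and $u_n\in\cU_\delta(y_n)$ for a fixed $\delta$. Then every limit point of $u_n(m_{y_n}+\cdot,\cdot)$ has the additive family $cZ\ee^{\theta t}$, for some constant $c\in(0,\infty)$.
\end{corollary}

\begin{proof}
Let $Y$ be the family of $u^*$. For $s\ge0$ we have $Y(\cdot-s)\le Y$, so $Y(\cdot-s)=p(s)Y$ by Proposition \ref{P:extreme}. By Lemma \ref{L:finite}, $p(s)\in(0,1]$ and $p(s+s')=p(s)p(s')$. Hence $p(s)=\ee^{-\theta s}$ with $\theta\in[0,\infty)$, and $\theta>0$ because $u^*$ is not constant in time. Put $Z:=Y(0)$.

If $u_n=u^{z_n}_{\beta_n}$, then $u_n\le G^{z_n}(\cdot+1/\delta,\cdot)$. Translate both sides by $m_{y_n}$ and take limits along a subsequence. Both limits belong to $\cE$ by Lemma \ref{L:trap}. The larger one is critical by \eqref{steepG}, so it is a time translate of $u^*$. Proposition \ref{P:extreme} concludes the proof.
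\end{proof}

\begin{proof}[Proof of Theorem \ref{T:LS}]
(i) Fix $s$. Almost surely $\tau_y>s$ for large $y$, and then
\begin{equation}\label{cond}
\bP_0(\tau_y>m_y+t\,|\,\sF_s)=\prod_i\big(1-G^y(m_y+t-s,X_i(s))\big).
\end{equation}
By Lemma \ref{L:crit} and \eqref{mart}, this converges to $\bE_0[\exp(-Z\ee^{\theta t})\,|\,\sF_s]$ as $y\to\infty$. Now let $s\to\infty$.

(ii) Let $\beta:=u^*(\cdot,y)$. By comparison, $u^*$ dominates the fronts with boundary values $\beta\one_{[-n,\infty)}$, and hence their increasing limit $u^y_\beta$. By concavity, $\beta(r)\ge\ee^{\theta r}\beta(0)$ for $r\le0$. So the product in \eqref{front} vanishes when $W_y(\theta)=\infty$. This gives $\bP_x(W_y(\theta)=\infty)\le u^*(t,x)$, which tends to $0$ as $t\to-\infty$.

For $\eta\ge\theta$ we thus have $0<W_y(\eta)<\infty$, and we can define $c_y=c_y(\eta)$ by $\bE_0\ee^{-c_yW_y(\eta)}=\frac12$. Let
$$
w^y(t,x):=1-\bE_x\exp\big(-c_y\ee^{\eta t}W_y(\eta)\big).
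$$
This is the function \eqref{front} with boundary value $1-\exp(-c_y\ee^{\eta t})$ at $y$. At $x=y$, the difference $w^y-u^*$ has the sign of
$$
c_y-\ee^{-\eta t}\big(-\log\bE_y\exp(-Z\ee^{\theta t})\big).
$$
This expression is nondecreasing in $t$, because $\eta\ge\theta$ and $q\mapsto-\log\bE_y\ee^{-qZ}$ is concave and vanishes at $0$. Replace the boundary value of $w^y$ by $0$ before time $-n$. The difference with $u^*$ is then upcrossing on the boundary of $[-n,\infty)\times(-\infty,y]$. Applying Lemma \ref{L:sturm} and letting $n\to\infty$, we get $w^y\succeq u^*$.

Any limit point $w$ of $w^y$ as $y\to\infty$ therefore satisfies $w(0,0)=\frac12$ and $w\succeq u^*\succeq w$. By Lemma \ref{L:crit}, $w=u^*$. As in \eqref{cond}, we obtain for all $q=\ee^{\eta t}>0$ and $s\ge0$
$$
\bE_0\big[\ee^{-qc_yW_y(\eta)}\,\big|\,\sF_s\big]\longrightarrow\bE_0\big[\exp(-Zq^{\theta/\eta})\,\big|\,\sF_s\big].
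$$
This is the announced stable convergence. For $\eta=\theta$ the limit is $Z$, which is $\sF_\infty$-measurable, so the convergence holds in probability.
\end{proof}

\section{Proof of Theorem \ref{T:ext}}\label{S:ext}

By Proposition \ref{P:tight} and the remark following its proof, $\sN(m_y)-y$ is tight in $\cM$ and $\sH_y-m_y$ is tight in $\cM'$. Extract a subsequence along which both converge stably, to $\sN_\infty$ and $\sH_\infty$.

For $g\in C_c^+(\R)\setminus\{0\}$, let
$$
u_{g,y}(t,x):=1-\bE_x\,\ee^{-\langle g,\sN(t)-y\rangle},
$$
extended by $0$ to $t<0$. To the left of the support of $g(\cdot-y)$, this is a front. It belongs to $\cU_\delta(y)$ for some $\delta=\delta(g)$, because $u_{g,y}(t,x)\ge E_x[1-\ee^{-g(B_t-y)}]$. Corollary \ref{C:liouville} and the computation \eqref{cond}, along a further subsequence, give a constant $\Psi(g)\in(0,\infty)$ such that
\begin{equation}\label{laplace}
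\bE_0\big[\ee^{-\langle g,\sN_\infty\rangle}\,\big|\,\sF_\infty\big]=\ee^{-Z\Psi(g)}.
\end{equation}
This identity determines $\Psi(g)$. So the further extraction was not needed, and
\begin{equation}\label{ulim}
u_{g,y}(m_y+t,0)\longrightarrow1-\bE_0\exp\big(-\Psi(g)Z\ee^{\theta t}\big),\qquad t\in\R .
\end{equation}

Put $\Psi(0):=0$. By \eqref{laplace}, $\Psi$ is continuous under uniform convergence with supports in a fixed compact set. Using a regular conditional law and a countable dense set of functions $g$, we see that $\ee^{-q\Psi}$ is the Laplace functional of a point measure for almost every value $q$ of $Z$. These values can be arbitrarily small. Indeed, with positive probability there is a single particle at time $s$ and it lies in $[-1,1]$, and then $Z=\ee^{-\theta s}Z^{1,s}$ by \eqref{add}. Here the laws of $Z$ under $\bP_x$, $|x|\le1$, are tight by the continuity of $u^*$. Taking independent sums and limits, we find that $\ee^{-q\Psi}$ is the Laplace functional of a point measure for every $q>0$.

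So $\ee^{-\Psi}$ defines an infinitely divisible point measure. Such a point measure is a Poisson sum of clusters \cite[Theorem 6.1]{Kal}, that is, $\Psi(g)=\Lambda[g]$ for a unique measure $\Lambda$ on nonzero point measures. Since $\sN_\infty\in\cM$, the measure $\Lambda$ is carried by $\cM$. This proves the first convergence.

For the arrivals, we use instead the fronts
$$
1-\bE_x\,\ee^{-\langle g,\sH_y-t\rangle}=u^y_\beta(t,x),\qquad\beta(r):=1-\ee^{-g(-r)}.
$$
The same argument shows that $\sH_\infty$ has the conditional law of $\sL(Z\Lambda')$ for some $\Lambda'$. Changing $t$ now amounts to translating $g$, so the analogue of \eqref{ulim} gives
\begin{equation}\label{cov}
\Lambda'[g(\cdot-t)]=\ee^{\theta t}\Lambda'[g].
\end{equation}
By the uniqueness of $\Lambda'$, for every measurable set $A$,
$$
\Lambda'(\min\nu\le t,\ \nu-\min\nu\in A)=\ee^{\theta t}\,\Lambda'(\min\nu\le0,\ \nu-\min\nu\in A).
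$$
Finally, $\Lambda'(\min\nu\le0)=1$ by Theorem \ref{T:LS}(i). This is \eqref{deco}, where $\sD$ has the law of $\nu-\min\nu$ under the restriction of $\Lambda'$ to $\{\min\nu\le0\}$.\qed

\section{Random environments: proof of Theorem \ref{T:erg}}\label{S:erg}

\begin{lemma}\label{L:mom}
For $\eta>\lambda_0$ there is a deterministic $C$ such that, $\mathbb P$-almost surely, for $0\le y-x\le1$,
$$
\bE_xW_y(\eta)\ge\ee^{-\sqrt\eta},\qquad\bE_x[W_y(\eta)^2]\le C .
$$
\end{lemma}

\begin{proof}
The lower bound is obtained by following one line of descent. For the upper bound, kill particles at $y-L$, where $L\ge2$. As $\eta$ exceeds the principal Dirichlet eigenvalue of $(y-L,y)$, the first two moments $\varphi(x)$ and $\psi(x)$ of $W_y(\eta)$ are then finite. They vanish at $y-L$, equal $1$ at $y$, and solve
$$
\varphi''+(\xi-\eta)\varphi=0,\qquad\psi''+(\xi-2\eta)\psi=-2\xi\varphi^2 .
$$
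The form $\int(f'^2+(\eta-\xi)f^2)$ is coercive on $H^1(\R)$, with a constant depending only on $\eta-\lambda_0$ and $b$. After subtracting a fixed cutoff function near $y$, this bounds $\varphi$, and then $\psi$, in $H^1\subset L^\infty$, uniformly in $L$. Let $L\to\infty$.
\end{proof}

The function $\eta\mapsto\log\bE_0W_1(\eta)$ is strictly convex, so $\gamma$ is finite and strictly concave. Also $\sqrt{\eta-b}\le\gamma(\eta)\le\sqrt\eta$ for $\eta>b$. These two facts give the existence of $\eta^*$. By the branching property, $\log\bE_xW_y(\eta)$ is an additive function of the interval $[x,y]$. The ergodic theorem and monotonicity in $\eta$ show that, $\mathbb P$-almost surely,
\begin{equation}\label{lyap}
\frac1n\log\bE_0W_n(\eta)\to-\gamma(\eta)\qquad\text{for all }\eta>\lambda_0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:erg}(i)]
Fix an environment for which Lemma \ref{L:mom} and \eqref{lyap} hold.

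\emph{Step 1: $\theta\ge\lambda_0$.} Let $\lambda$ and $\chi>0$ be the principal Dirichlet eigenvalue and eigenfunction of $\partial_x^2+\xi$ on a bounded interval $I$. The function $F(t):=\int_Iu^*(t,x)\chi(x)\dd x$ satisfies
$$
F'(t)\ge\big(\lambda-b\sup\nolimits_Iu^*(t,\cdot)\big)F(t).
$$
So $F(t)\le\ee^{(\lambda-o(1))t}$ as $t\to-\infty$. On the other hand, $F(t)\ge\ee^{\theta t}F(0)$ for $t\le0$ by concavity. Thus $\theta\ge\lambda$, and $\lambda\to\lambda_0$ as $I$ increases to $\R$.

\emph{Step 2: $\theta\ge\eta^*$.} If not, choose $\eta\in(\theta,\eta^*)$ and $p\in(1,2]$ with $p\eta<\eta^*$. Given the tree stopped at level $n$,
\begin{equation}\label{step}
W_{n+1}(\eta)=\sum_{T\in\sH_n}\ee^{-\eta T}\,W^{(T)},
\end{equation}
where the $W^{(T)}$ are independent and distributed as $W_{n+1}(\eta)$ under $\bP_n$. Hence $\bar W_n:=W_n(\eta)/\bE_0W_n(\eta)$ is a martingale. By the von Bahr--Esseen inequality and Lemma \ref{L:mom},
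$$
\bE_0|\bar W_{n+1}-\bar W_n|^p\le C\,\frac{\bE_0W_n(p\eta)}{(\bE_0W_n(\eta))^p}=\ee^{n(p\gamma(\eta)-\gamma(p\eta)+o(1))},
$$
which decays exponentially. So $\bar W_n$ converges almost surely to a limit of mean $1$. On the event where this limit is positive, $c_n(\eta)W_n(\eta)$ converges almost surely in $[0,\infty]$ along a deterministic subsequence. This contradicts Theorem \ref{T:LS}(ii), since $\mathbf S$ is not constant.

\emph{Step 3: $\theta\le\eta^*$.} Suppose that $\theta>\eta^*$, and write $W_n=W_n(\theta)$ and $c_n=c_n(\theta)$. We have $c_n\ee^{-\theta\tau_n}\le c_nW_n\to Z$. By Theorem \ref{T:LS}(i), the conditional limit law of $\tau_n-m_n$ given $\sF_\infty$ is unbounded below. This forces $c_n\ee^{-\theta m_n}\to0$, and hence $\ee^{-\theta\tau_n}/W_n\to0$ in probability.

By \eqref{step} and Lemma \ref{L:mom}, the conditional variance of $W_{n+1}$ is at most $C\ee^{-\theta\tau_n}W_n$. Therefore
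$$
\frac{W_{n+1}}{W_n\,\bE_n[W_{n+1}]}\to1\quad\text{in probability},\qquad\text{and so}\qquad\frac{c_{n+1}}{c_n}\,\bE_n[W_{n+1}]\to1 .
$$
With \eqref{lyap} we get $\frac1n\log c_n\to\gamma(\theta)$, so that $\frac1n\log W_n\to-\gamma(\theta)$ in probability. For $\eta\in(\eta^*,\theta)$ we have $W_n\le W_n(\eta)^{\theta/\eta}$. Markov's inequality now yields $\gamma(\theta)/\theta\ge\gamma(\eta)/\eta$, which contradicts the definition of $\eta^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:erg}(ii)]
For $g\in C_c^+(\R)\setminus\{0\}$, put $\Psi_\xi(g):=\exp(-\eta^*\del_\xi(u_{g,0}))$. This is a measurable function of $\xi$, by \eqref{integral}. By stationarity, the quantity
\begin{equation}\label{err}
\sup_t\big|u_{g,y}(t,0)-G^y\big(t-\del_{\xi^y}(u_{g,0}),0\big)\big|
\end{equation}
has the same law as the supremum in Theorem \ref{T:delay}, taken with $u=u_{g,0}$ and $x=-y$. It therefore tends to $0$ in probability.

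Let $\mathcal G$ be a countable set of such functions $g$ which determines laws on $\cM$. Any sequence $y\to\infty$ has a subsequence $(y_n)$ along which \eqref{err} tends to $0$ almost surely, for all $g\in\mathcal G$. Fix an environment for which this holds and $\theta=\eta^*$. Take any further subsequence along which Theorem \ref{T:ext} applies, with limit $\Lambda$. Comparing \eqref{ulim} with Theorem \ref{T:LS}(i), we obtain along it
\begin{equation}\label{match}
\Psi_{\xi^{y_n}}(g)\to\Lambda[g],\qquad g\in\mathcal G .
\end{equation}
Any given function can be included in $\mathcal G$. This proves the convergence stated in the theorem, with $\Psi_{\xi^y}(g)$ in place of $\Lambda_{\xi^y}[g]$.

It remains to show that $\Psi_\xi$ is of the form $\Lambda_\xi[\cdot]$. Consider the laws of $\sL(\Lambda)$, where $\Lambda$ ranges over all limits in Theorem \ref{T:ext} for all environments with $\theta=\eta^*$. We claim that they form a tight family. Fix $K$. By the remark following the proof of Proposition \ref{P:tight}, we have $\limsup_yu_{g,y}(m_y+K,0)\le\frac12$ for all $\xi$ in each of the following cases:
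\begin{itemize}
\item $g$ is supported in $[R,\infty)$, with $R$ large in terms of $K$;
\item $g\le\eps\one_{[-R,\infty)}$, with $\eps$ small in terms of $K$ and $R$.
\end{itemize}
As $\bE_0\ee^{-Z}=\frac12$, \eqref{ulim} then gives $\Lambda[g]\le\ee^{-\eta^*K}$. Since $K$ is arbitrary, the claim follows.

The closure $\mathcal K$ of this family is compact and consists of infinitely divisible laws. The map which sends a law to its Laplace exponents on $\mathcal G$ is a homeomorphism from $\mathcal K$ onto a compact set $\mathcal C\subset\R^{\mathcal G}$. By \eqref{match}, the distance from $(\Psi_{\xi^{y_n}}(g))_{g\in\mathcal G}$ to $\mathcal C$ tends to $0$ almost surely. The law of this distance does not depend on $n$, so $(\Psi_\xi(g))_{g\in\mathcal G}\in\mathcal C$ almost surely. This defines $\Lambda_\xi$ measurably, and enlarging $\mathcal G$ changes it only on a null set.

The proof for the arrivals is the same. The relations \eqref{cov} and $\Lambda'(\min\nu\le0)=1$ are preserved under convergence in law in $\cM'$, so $\Lambda'_\xi$ has the form \eqref{deco}.
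\end{proof}

\begin{proof}[Proof of Theorem \ref{T:erg}(iii)]
By stationarity, $V(\tau_y)$ has the law of $(\xi,\sN(\tau_0))$ under $\mathbb P(\mathrm d\xi)\bP^\xi_{-y}$. The first claim thus follows from Theorem \ref{T:tip}.

For the second, note that given $\sF_{\tau_k}$, the variable $\tau_{k+1}-\tau_k$ is stochastically smaller than $\tau_1$ in the constant environment $a$. The latter has exponential tails. For $x<0$, define a finite measure on $\cM$ by
$$
\mu^\xi_x:=\bE_x\int_{\tau_0}^{\tau_1}\delta_{\sN(t)}\dd t .
$$
By this tail bound and Lemma \ref{L:trap}, the times with $|t-m(x,0)|>K$ contribute a small mass when $K$ is large. Proposition \ref{P:tight} then shows that the measures $\mu_x^\xi$ are tight as $x\to-\infty$. Their limit points do not charge the empty configuration, since a line of descent of the particle which hits $0$ at time $\tau_0$ stays within a tight distance of $0$ until $\tau_1$. The Laplace functional of $\mu^\xi_x$ is $\int(f_0-f_1)(t,x)\dd t$, where
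$$
f_j(t,x):=1-\bE_x\big[\ee^{-\langle g,\sN(t)\rangle};\,\tau_j>t\big],\qquad j=0,1,
$$
are fronts. It converges by \eqref{integral}. Hence $\mu_x^\xi$ converges weakly to a measure $\mu^\xi$.

For bounded continuous $F$, stationarity gives as $k\to\infty$
$$
\mathbb E\,\bE_0\int_{\tau_k}^{\tau_{k+1}}F(V(t))\dd t\longrightarrow\pi(F):=\mathbb E\int F(\xi^{\max\nu},\nu-\max\nu)\,\mu^\xi(\mathrm d\nu).
$$
Thus $\frac1n\mathbb E\,\bE_0\int_0^{\tau_n}F(V(t))\dd t\to\pi(F)$.

Finally, $\bE_x\tau_y$ is a subadditive function of the interval $[x,y]$. By Kingman's theorem and ergodicity, $\bE_0\tau_n/n$ converges to a constant $\kappa$, which is positive by \eqref{speed}. Since $\tau_n/n$ is bounded in $L^2$ and $\tau_n-m_n$ is tight, $\tau_n/n\to\kappa$ in $L^1$ under the annealed law. Taking $n=\lfloor T/\kappa\rfloor$, we conclude that
$$
\frac1T\int_0^T\mathbb E\,\bE_0F(V(t))\dd t\longrightarrow\frac{\pi(F)}\kappa .
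$$
This completes the proof.
\end{proof}

\end{document}
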